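\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\title{Biased diffusion among Poisson obstacles:\\ stable fluctuations at arbitrarily weak bias}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\bQ{\mathbf{Q}}
\def\V{\mathcal{V}}
\def\En{\mathcal{E}}
\def\F{\mathcal{F}}
\def\K{\mathcal{K}}
\def\Cc{\mathcal{C}}
\def\eps{\varepsilon}
\def\sC{\mathsf{C}}
\def\rad{\mathrm{rad}}
\def\one{\mathbf{1}}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{hyp}{Hypothesis}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\Box$\par\medskip}

\begin{document}
\maketitle

\begin{abstract}
We study Brownian motion with a constant drift, reflected by overlapping unit balls centred at the points of a Poisson process in $\R^d$. This is the continuum form of biased random walk on a percolation cluster, which is Gaussian at weak bias. We show that in dimension $d\ge3$ the continuum model has no Gaussian ballistic regime. At every sufficiently weak bias the speed is positive, and the fluctuations converge to a totally skewed stable law of index $(2d-1)/(2d-3)$. The index depends neither on the bias nor on the density of obstacles; in three dimensions the fluctuations have order $t^{3/5}$. The traps responsible are pockets entered through a narrow neck, and the main step is to prove that they give the regeneration time a pure power-law tail. In the plane the index is $3$, and the weak-bias fluctuations are Gaussian. At strong bias the speed vanishes. We assume local uniqueness of the vacant set, which holds whenever the obstacles do not percolate.
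\end{abstract}

\section{Introduction}

A field applied to a particle in a disordered medium drives it forward, but also holds it in dead ends. Barma and Dhar \cite{BD} predicted that the second effect prevails at strong bias. This was proved on Galton--Watson trees in \cite{LPP}, and on percolation clusters of $\Z^d$ in \cite{BGP,Szn}; the transition on $\Z^d$ was shown to be sharp in \cite{FH}. It has long been expected that the slowdown is that of Bouchaud's trap model \cite{Bou}, with power-law trapping times and stable limit laws. Discreteness can obstruct such limits \cite{BAFGH}. Ben Arous and Hammond \cite{BAH} removed the obstruction on trees by making the biases random and non-lattice, and obtained a pure power law for the strength of a trap, from which Hammond \cite{Ham} derived a stable limit. On $\Z^d$, a stable limit is known when heavy tails are put into the conductances \cite{FK}.

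On a percolation cluster the heavy tails are created by the bias, and they become lighter as the bias is reduced. A weakly biased walk therefore satisfies a central limit theorem \cite{Szn,FH}. In this paper we consider the basic model in which the geometry of the medium is itself continuous: the Swiss cheese, or overlapping Lorentz, model. We find a pure power law and a stable limit, as the non-lattice theory suggests. However, they come from a different kind of trap, which does not weaken as the bias tends to zero. In dimension three and above, the lattice picture of a Gaussian weak-bias phase is false for this model, however dilute the obstacles are.

The relevant geometric feature was identified by Halperin, Feng and Sen \cite{HFS}. They observed that a gap of width $\eps$ between spheres has conductance of order $\eps^{d-3/2}$, and argued that this changes the transport exponents at the percolation threshold; see \cite{HMFF} for simulations of the unbiased motion. For the driven lattice Lorentz gas at low density, superdiffusion is only transient \cite{LF}. Unbiased reflecting diffusions on continuum clusters without narrow bottlenecks are treated in \cite{Tak}. Traps that are hard to enter as well as to leave are familiar from anomalous heat-kernel decay among random conductances \cite{BBHK}. We know of no earlier limit theorem for the biased diffusion considered here.

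\bigskip

We now define the model. We write $x=(x_1,x^\perp)\in\R^d$, and call $x_1$ the \emph{level} of $x$. Balls are denoted by $B(x,r)$, with $B_r=B(0,r)$, and cubes by $\Lambda(x,r)=x+(-r,r)^d$.

\begin{definition}
Let $d\ge2$ and $u>0$. Under $\P$, let $\omega$ be a Poisson process of intensity $u$ in $\R^d$. The obstacles are the closed unit balls centred at its points. We set
$$
h(x)=\inf_{p\in\omega}|x-p|^2-1,\qquad \V=\{h>0\},
$$
and call $\V$ the vacant set.
\end{definition}

We assume that $\V$ is supercritical in the usual finite-size sense.

\begin{hyp}\label{hyp}
With probability tending to one as $K\to\infty$, the set $\V\cap\Lambda(0,K)$ contains a path of diameter at least $K/10$, and any two paths of diameter at least $K/10$ in $\V\cap\Lambda(0,3K)$ are connected in $\V\cap\Lambda(0,4K)$.
\end{hyp}

The hypothesis holds for every $u<u_c$, where $u_c$ is the percolation threshold of the obstacles (Appendix \ref{appb}). In the plane this is the whole supercritical phase of $\V$ \cite{Roy}. For $d\geq3$ it is expected to hold throughout that phase, but we verify it only for $u<u_c$. It implies that $\V$ has a unique unbounded component, which we call $D$.

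\begin{definition}
Let $\lambda>0$ and $m(dx)=e^{2\lambda x_1}dx$. Under $P^\omega_x$, let $X$ be the diffusion started at $x$ with generator $\mathcal L=\frac12\sum_i\partial_i^2+\lambda\partial_1$ and normal reflection on the obstacles. On $D$ it is $m$-symmetric, with Dirichlet form
$$
\En(f)=\frac12\int_D|\nabla f|^2\,dm .
$$
The annealed law is $\bP=\E[P_0^\omega(\cdot)\mid 0\in D]$.
\end{definition}

The vacant set is almost surely locally Lipschitz, by Lemma \ref{lemdir}. The process is therefore defined from every point of $\overline\V$ by \cite{BH}, localization and Girsanov's theorem. It does not explode, because $m(B_r)\le Ce^{Cr}$ \cite[Section 5.7]{FOT}. Our exponents are
$$
\beta=d-\frac32,\qquad \alpha=1+\frac1\beta=\frac{2d-1}{2d-3}.
$$
Thus $\alpha=3$ if $d=2$, $\alpha=5/3$ if $d=3$, and $1<\alpha<2$ for every $d\ge3$.

\begin{theorem}\label{thmone}
Assume Hypothesis \ref{hyp}. There is $\lambda_0=\lambda_0(d,u)>0$ such that, for $0<\lambda<\lambda_0$, we have $X_t/t\to ve_1$ $\bP$-almost surely, for a constant $v>0$. Moreover, under $\bP$, as $t\to\infty$:
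\begin{enumerate}
\item If $d\ge3$, then, in the sense of finite-dimensional distributions,
$$
\Big(\frac{X_{st}-vst\,e_1}{t^{1/\alpha}}\Big)_{s\ge0}\ \longrightarrow\ \big(-\mathcal S_s\,e_1\big)_{s\ge0},
$$
where $\mathcal S$ is a non-degenerate, centred $\alpha$-stable L\'evy process with no negative jumps.
\item If $d=2$, then $(t^{-1/2}(X_{st}-vst\,e_1))_{s\geq0}$ converges in law to a Brownian motion with non-degenerate covariance.
\end{enumerate}
\end{theorem}

The next result concerns all biases. It shows that some restriction on $\lambda$ is needed in Theorem \ref{thmone}, and that for $d\ge3$ no bias restores the central limit theorem.

\begin{theorem}\label{thmtwo}
Assume Hypothesis \ref{hyp}. For every $\lambda>0$ there is a constant $v\ge0$ such that $X_t/t\to ve_1$ $\bP$-almost surely. We have $v=0$ for all sufficiently large $\lambda$. If $d\ge3$ and $v>0$, then, for every $A>0$,
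$$
\lim_{t\to\infty}\ \sup_{a\in\R}\ \bP\big(|X_t\cdot e_1-a|\le A\sqrt t\big)=0 .
$$
\end{theorem}

In Section \ref{secreg} we cut the trajectory into independent and identically distributed pieces. Let $\Delta$ be the duration of one piece. Theorem \ref{thmone} rests on the following counterpart of the power law of \cite{BAH}.

\begin{theorem}\label{thmthree}
Assume Hypothesis \ref{hyp}, and let $d\ge2$ and $0<\lambda<\lambda_0$. There is $c_0\in(0,\infty)$ such that $\bP(\Delta>t)\sim c_0t^{-\alpha}$ as $t\to\infty$.
\end{theorem}

\noindent{\bf Remark.} The exponent has a simple explanation. A group of $d+1$ obstacles can enclose a pocket whose only entrance is the gap between $d$ of them. This gap has width less than $\eps$ with probability of order $\eps$. A passing particle enters with probability of order $\eps^\beta$, and then stays for a time of order $\eps^{-\beta}$. Taking $\eps=t^{-1/\beta}$ gives the tail $t^{-1-1/\beta}$. Most of the work lies in showing that no other configuration, however degenerate, does better. We do not determine the best value of $\lambda_0$, nor show that the transition to zero speed is sharp, and the limit laws are annealed.

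\subsection{The structure of the paper}

Section \ref{secpoin} states a deterministic Poincar\'e inequality for the complement of an arbitrary union of unit balls, with the sharp power of the narrowest gap. Its proof is deferred to Appendix \ref{appa}. In Section \ref{seccoarse} we combine it with a coarse graining to bound hitting probabilities and occupation times. Section \ref{secreg} constructs the regeneration times and bounds their tail from above. Section \ref{secneck} analyses a single closing gap. Theorem \ref{thmthree} is proved in Section \ref{sectail}, and Theorems \ref{thmone} and \ref{thmtwo} in Section \ref{secend}.

Hypothesis \ref{hyp} is in force throughout. Constants $c,C$ may depend on $d$, $u$ and $\lambda$. Constants written $\sC$ do not depend on $\lambda$. Both may change from line to line.

\section{The Poincar\'e constant of the vacant set}\label{secpoin}

For an affinely independent set $Y$ with $2\le|Y|\le d+1$, let $\rad(Y)$ be the radius of its circumsphere within its affine hull. Whenever we write $\rad(Y)$, the set $Y$ is understood to be of this kind. For bounded $A\subset\R^d$, put
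$$
\eps(A)=1\wedge\min\big\{|\rad(Y)^2-1|:Y\subset\omega\cap A\big\}.
$$
We call $\omega$ \emph{generic} if $\eps(A)>0$ for every bounded $A$. This holds almost surely.

\begin{lemma}\label{lemdir}
Suppose that $0\le h(x)<\eps\le\eps(B(x,3))$. There is a unit vector $\xi$ such that $\xi\cdot(x-p)\ge\sqrt\eps$ for all $p\in\omega$ with $|x-p|^2<1+\eps$.
\end{lemma}

\begin{proof}
Let the smallest closed ball containing these points $p$ have centre $q$ and radius $r$. Then $r^2<1+\eps$. Either $r=0$ or $r=\rad(Y)$ for a subset $Y$ of the points, so in fact $r^2\le1-\eps$. Hence $x\ne q$, and
$$
2(x-p)\cdot(x-q)=|x-p|^2+|x-q|^2-|p-q|^2\ge\eps+|x-q|^2\ge2\sqrt\eps\,|x-q|.
$$
Take $\xi=(x-q)/|x-q|$.
\end{proof}

In particular, near each boundary point, $\V$ is the region above a Lipschitz graph in the direction $\xi$. The size of the neighbourhood and the Lipschitz constant depend only on $\eps$.

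\begin{prop}\label{proppoin}
Let $\Lambda=\Lambda(x,s)$ and $\Lambda'=\Lambda(x,s+5)$. Suppose that $N\ge2+s+|\omega\cap\Lambda'|$ and $0<\eps\le\eps(\Lambda')$.
\begin{enumerate}
\item There is a continuous deformation of $\V\cap\Lambda$, within $\V$, into $\{h\ge\eps/2\}$. It moves points by at most $1/2$, and fixes those with $h\ge\eps/2$.
\item Let $o\in\Lambda$ satisfy $\omega\cap B(o,10)=\emptyset$. Let $V$ and $V'$ be the components of $o$ in $\V\cap\Lambda$ and $\V\cap\Lambda'$, and let $f_o$ denote the mean of $f$ over $B(o,1/10)$. For $f\in H^1(V')$ and $0<\delta\le\infty$,
$$
\int_{V\cap\{h<\delta\}}|f-f_o|^2\,dx\le N^{\sC}\big((\delta\wedge1)+\sqrt\eps\big)\,\eps^{-\beta}\int_{V'}|\nabla f|^2\,dx,
$$
where $\sC$ depends only on $d$.
\end{enumerate}
\end{prop}

The case $\delta=\infty$ bounds the strength of every trap. The case of small $\delta$ will show that the strongest traps are not confined to a thin layer around the obstacles.

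\section{Coarse graining and quenched estimates}\label{seccoarse}

\subsection{Good sites, clear sites and islands}

Let $K$ be large. The points of $K\Z^d$ are called \emph{sites}, and the \emph{block} of a site $z$ is $\Lambda_z=z+[-K/2,K/2)^d$. A \emph{step} is a distance $K$ in the supremum norm. Sites one step apart are $*$-adjacent. A path of sites is a nearest-neighbour path unless stated otherwise.

Suppose for now that the sites have been divided in some way into good and bad ones, and that the $*$-connected clusters of bad sites are finite.

\begin{definition}
A finite $*$-connected set of sites is \emph{dense} if more than $1/300$ of its sites are bad. A site is \emph{clear} if it is more than $100|\K|$ steps from every bad cluster $\K$. An \emph{island} is a $*$-connected component of the sites that are not clear. A site is \emph{anchored} if it begins an infinite self-avoiding path of good sites.
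\end{definition}

\begin{lemma}\label{lemisland}
Any two sites of an island, distinct or not, lie in a common dense set. Any two clear sites are joined by a good path. A clear site $z$ is anchored, by a path in the cone $\{w:99|w^\perp-z^\perp|_\infty\le w_1-z_1\}$.
\end{lemma}

\begin{proof}
Two sites of an island are linked by a chain of distinct bad clusters $\K_i$ whose $100|\K_i|$-step neighbourhoods touch successively. Joining the two sites and the clusters by $*$-paths adds at most $200\sum|\K_i|$ sites, so the result is dense.

The outer $*$-boundary of a finite bad cluster is a connected set of good sites \cite{Tim}. A path from a clear site, to another clear site or to infinity, can therefore be made good by a \emph{detour} along this boundary for each cluster it meets. Apply this to the column $z+jKe_1$, $j\ge0$. A cluster that it meets at height $j$ has fewer than $j/100$ sites, so the detours stay in the cone.
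\end{proof}

If the labels have a fixed range of dependence and the probability of being bad is small enough, then Peierls' argument gives, for every site $z$ and every $n\geq1$,
\begin{equation}\label{peierls}
\P\big(\text{some $*$-connected set of $n$ sites containing $z$ has at least $n/600$ bad sites}\big)\le e^{-2n}.
\end{equation}
We now specify the labels. The gates in the next definition are the places where we will make the diffusion regenerate.

\begin{definition}
A point $o$ is a \emph{gate} if $o_1\in100\Z$, $\omega\cap B(o,100)=\emptyset$, and a simple path in $\V$ runs from level $o_1-20K$ to level $o_1+20K$ within the double cone
$$
\{y:100|y^\perp-o^\perp|\le|y_1-o_1|\le20K\},
$$
agreeing with the axis of the cone inside $B(o,99)$. Given $\eps_0>0$, a site $z$ is \emph{good} if
\begin{enumerate}
\item[(G1)] the event in Hypothesis \ref{hyp}, translated to $z$, occurs;
\item[(G2)] $\Lambda_z$ contains a gate, in which case we fix one and call it $o_z$;
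\item[(G3)] $\eps(\Lambda(z,30K))\ge\eps_0$ and $|\omega\cap\Lambda(z,30K)|\le1/\eps_0$.
\end{enumerate}
\end{definition}

Conditions (G1) and (G2) depend only on $\omega\cap\Lambda(z,25K)$.

\begin{lemma}
By choosing $K$ and then $\eps_0$, the probability that a site is good can be made arbitrarily close to one.
\end{lemma}

\begin{proof}
Only (G2) needs an argument. First use (G1) alone as the definition of goodness, at a scale for which (\ref{peierls}) holds. The column above a clear site, with its detours, gives an unbounded path in $\V$ whose transverse displacement is logarithmic in its level. There is a similar path going down. Hence, for some $r$ and with positive probability, each half of the infinite double cone at $0$ contains an unbounded vacant path that starts in $B_r$ and avoids $\{|y_1|<100\}$. Deleting the points of $\omega$ in $B_{r+100}$ shows that, with positive probability, $0$ is a gate for every large $K$. The ergodic theorem for translations by $100\Z^d$ now shows that the probability of (G2) tends to one.
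\end{proof}

Fix $K$ and $\eps_0$, depending only on $d$ and $u$, so that (\ref{peierls}) holds. For a good site $z$, let $V_z$ be the component of $o_z$ in $\V\cap\Lambda(z,4K)$. By (G1), it contains the gates of the good neighbours of $z$, and every point of $\Lambda(z,2K)$ that lies in an unbounded component of $\V$. Islands are almost surely finite, so Lemma \ref{lemisland} shows that $D$ exists and is unique. For anchored $z$, we have $D\cap\Lambda(z,2K)\subset V_z\subset D$.

For an integer $L\ge2$, set
$$
M_L=1+\max\{|S|:S\text{ is dense and meets }B_{10L}\},\qquad R_L=Le^{\lambda M_L},\qquad \eps_L=\eps(B_{10L}),
$$
with $\max\emptyset=0$. Islands meeting $B_{10L}$ are less than $M_L$ steps across. We will also need regions in which islands are much smaller than this. Put $\ell=(\log L)^{10}$ and $b=(\log L)^{1/(4d)}$, and tile $\R^d$ with cubes of side $\ell$, called $L$-cells. An $L$-cell is \emph{poor} if it, or a $*$-adjacent cell, meets a dense set of cardinality in $[b,(\log L)^2]$.

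\begin{definition}
Fix a large integer $L_1=L_1(d,u,\lambda)$. For $L\ge L_1$, a generic configuration is \emph{$L$-regular} if, for every $L'\ge L$, we have $M_{L'}\le(\log L')^2$ and $|\omega\cap B_{10L'}|\le L'^{\,d+1}$, and no $*$-connected family of at least $(\log L')^2$ poor $L'$-cells meets $B_{L'}$. Let $L_0(\omega)$ be the least such $L$.
\end{definition}

\begin{lemma}\label{lemrobust}
There are random variables $L_*$ and $M_L^*$, the latter increasing in $L$, such that $L_0(\omega\cup Y)\le L_*(\omega)$ and $M_L(\omega\cup Y)\le M^*_L(\omega)$ whenever $|Y|\le d+1$ and $\omega\cup Y$ is generic. They satisfy
$$
\P(M_L^*>n)\le\sC L^de^{-2n},\qquad \P(L_*>L)\le Ce^{-c(\log L)^2}.
$$
\end{lemma}

\begin{proof}
Adding $Y$ changes boundedly many labels. In a sufficiently large set that is dense for $\omega\cup Y$, at least $1/600$ of the sites are therefore bad for $\omega$. Define $M_L^*$ and poor cells with this smaller fraction, adding a constant to the former. The first bound follows from (\ref{peierls}). A cell is now poor with probability at most $C\ell^de^{-2b}$, which tends to zero, and poorness has bounded range of dependence among cells. Peierls' argument for cells and the Poisson tail bound give the second estimate.
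\end{proof}

\subsection{Energy estimates}

In the rest of this section, $\omega$ is $L$-regular, $M=M_L$ and $R=R_L$. Factors depending on $\lambda$ are absorbed in powers of $R$ by taking $L_1$ large.

Let $z$ be anchored, and put $e_z(f)=\int_{D\cap\Lambda(z,5K)}|\nabla f|^2dx$. By Proposition \ref{proppoin} and (G3), for each good neighbour $z'$,
\begin{equation}\label{locpoin}
\int_{V_z}|f-f_{o_z}|^2dx+|f_{o_z}-f_{o_{z'}}|^2\le\sC e_z(f).
\end{equation}
Also, if $f\ge0$ is a weak solution of $\mathcal Lf=-\phi$ in $D\cap\Lambda(z,5K)$, with the Neumann condition on the obstacles, then
\begin{equation}\label{harnack}
\sup_{D\cap\Lambda(z,2K)}f\le C\Big(\inf_{D\cap\Lambda(z,2K)}f+\|\phi\|_{L^d(D\cap\Lambda(z,5K),dx)}\Big).
\end{equation}
Indeed, (G3) and Lemma \ref{lemdir} cover the connected set $V_z$ by boundedly many charts with bounded Lipschitz constants. In each chart we flatten the boundary, reflect, and apply Moser's Harnack inequality \cite[Theorems 8.17 and 8.18]{GT}.

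Let $\F$ be the completion of the boundedly supported functions in $H^1(D)$ under $\En^{1/2}$. The next lemma shows in particular that $\F$ is a space of functions, so that the diffusion is transient.

\begin{lemma}\label{lemhardy}
For $f\in\F$, every anchored $z\in B_{2L}$, $0<\eps\le\eps_L$ and $0<\delta\le\infty$,
\begin{align}
\sum_{w\ \mathrm{clear}}\int_{D\cap\Lambda_w}f^2dm&\le C\En(f),\label{hardy}\\
\int_{D\cap\Lambda_z}f^2dm&\le R^{\sC}\En(f),\label{hardytwo}\\
\int_{D\cap B_L\cap\{h<\delta\}}f^2dm&\le R^{\sC}\big((\delta\wedge1)+\sqrt\eps\big)\eps^{-\beta}\En(f).\label{gap}
\end{align}
\end{lemma}

\begin{proof}
We may suppose that $f$ has bounded support. For clear $w$, sum the increments in (\ref{locpoin}) along the path of Lemma \ref{lemisland}. By Cauchy--Schwarz,
$$
f_{o_w}^2\le C\sum_{w'}e^{\lambda(w'_1-w_1)}e_{w'}(f),
$$
where $w'$ ranges over the anchored sites in the cone above $w$. Multiply by $e^{2\lambda w_1}$ and sum over $w$. For fixed $w'$, the sum of $e^{-\lambda(w_1'-w_1)}$ over the cone below $w'$ is bounded. Hence $\sum_we^{2\lambda w_1}f_{o_w}^2\le C\En(f)$, and (\ref{locpoin}) gives (\ref{hardy}).

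An anchored site is joined to a clear site by a good path that stays within $M$ steps. On this region the density of $m$ varies by a factor of at most $e^{\sC\lambda M}$. This gives (\ref{hardytwo}).

Finally, a point of $D\cap\Lambda_w$, for any block $\Lambda_w$ meeting $B_L$, is joined within $\V\cap\Lambda(w,(M+6)K)$ to the gate of a clear site. Apply Proposition \ref{proppoin} to this cube and to each such gate, and sum over $w$, to obtain (\ref{gap}).
\end{proof}

The following bound on hitting probabilities does not involve $\eps_L$. It uses Agmon's exponential weights \cite{Agm}. We make the weight constant on islands, an idea related to the sealing of traps in \cite{FH}.

\begin{lemma}\label{lemhit}
For $x\in\overline D\cap B_L$ and a site $y\in B_L$,
$$
P_x^\omega\big(X\text{ visits }\overline\Lambda_y\big)\le C\,\Gamma(x)\exp\big\{\lambda(y_1-x_1)-c|x-y|/M\big\},
$$
where $\Gamma(x)=1$ if $x\in\Lambda(z,K)$ for a clear site $z$, and $\Gamma(x)=e^{CM}$ otherwise.
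\end{lemma}

\begin{proof}
We first treat $x\in\Lambda(z,K)$ with $z$ clear, allowing $|x|\le2L$. We may assume that $|x-y|\ge20dK$. The hitting probability $f$ is the equilibrium potential of $\overline\Lambda_y$. Comparison with a cut-off function gives $\En(f)\le Ce^{2\lambda y_1}$.

Let $\psi(w)$ be the least length spent in clear blocks by a path in $\R^d$ from $x$ to $w$. Then $|\nabla\psi|\le1$, and $\nabla\psi=0$ almost everywhere outside the clear blocks. Distinct islands are separated by clear blocks, and those meeting $B_{10L}$ are less than $M$ steps across. So we can choose $\psi_0\ge(c|x-y|/M-C)_+$ with $\{\psi<\psi_0\}\subset B(x,|x-y|/2)$.

Let $\varphi=(e^{-\sigma\psi}-e^{-\sigma\psi_0})_+$. Since $\varphi$ vanishes on $\overline\Lambda_y$, we have $\En(f,\varphi^2f)=0$. By (\ref{hardy}),
$$
\En(\varphi f)=\frac12\int_Df^2|\nabla\varphi|^2dm\le C\sigma^2\big(\En(\varphi f)+e^{-2\sigma\psi_0}\En(f)\big).
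$$
For a small constant $\sigma$, this gives $\En(\varphi f)\le e^{-2\sigma\psi_0}\En(f)$. On $\Lambda_z$ we have $\varphi+e^{-\sigma\psi_0}\ge c$. Another use of (\ref{hardy}) gives $\int_{D\cap\Lambda_z}f^2dm\le Ce^{2\lambda y_1-2\sigma\psi_0}$, and (\ref{harnack}) gives the bound at $x$.

For general $x$, the bound is trivial if $|x-y|\le CM$. Otherwise, apply the strong Markov property on leaving the island.
\end{proof}

We sum over $y$, using regularity at scale $|y|$ when $|y|>L$. For $|x|\le L/2$, $n\ge1$ and $s\ge(\log L)^5$, this gives
\begin{align}
P_x^\omega(X\text{ reaches level }x_1-n)&\le C\,\Gamma(x)M^de^{-\lambda n},\label{back}\\
P_x^\omega\big(X\text{ visits }\{y:y_1\le x_1+n,\ |y-x|\ge s\}\big)&\le Ce^{CM+\lambda n-\sqrt s}.\label{side}
\end{align}

\subsection{The time spent in a bounded set}

For bounded open $U$, let $\Theta_U=\int_0^\infty\one_U(X_s)ds$ and $q_t(y)=P_y^\omega(\Theta_U>t)$. Let $G$ be the Green operator of $X$. The Markov property gives
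\begin{equation}\label{excess}
E_x^\omega(\Theta_U-t)_+=G(\one_Uq_t)(x).
\end{equation}
The process watched only while in $U$ is symmetric and has lifetime $\Theta_U$ \cite[Section 6.2]{FOT}. Thus $q_t=e^{-t\mathcal A}1$ in $L^2(D\cap U,m)$, where $\mathcal A^{-1}=\one_UG\one_U$. This inverse is compact by Rellich's theorem. The eigenvalues $\mu_1\le\mu_2\le\cdots$ of $\mathcal A$ are the min-max values of $\En(f)/\int_{D\cap U}f^2dm$ on $\F$.

For anchored $z$, let $\nu_z$ be the restriction of $m$ to $D\cap\Lambda_z$, normalized to be a probability. Put $g_z=G(d\nu_z/dm)$.

\begin{prop}\label{proptime}
There is $C_1=C_1(d,u)\geq1$ such that, for anchored $z\in B_L$, $x\in\overline D\cap\Lambda(z,K)$ and $t\ge0$,
$$
E_x^\omega(\Theta_{B_L}-t)_+\le\Phi_L(t):=R_L^{C_1}\exp\big\{-t\,\eps_L^\beta R_L^{-C_1}\big\}.
$$
\end{prop}

\begin{proof}
Let $w\in B_{2L}$ be anchored. We have $d\nu_w/dm\le Ce^{-2\lambda w_1}$, because $\Lambda_w$ contains a gate. By (\ref{hardytwo}),
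$$
\En(g_w)=\int g_w\,d\nu_w\le\big(R^{\sC}e^{-2\lambda w_1}\En(g_w)\big)^{1/2}.
$$
The supremum of $g_w$ equals its supremum over $D\cap\Lambda_w$. Hence (\ref{harnack}) gives
\begin{equation}\label{gbound}
\En(g_w)+\sup g_w\le R^{\sC}e^{-2\lambda w_1}.
\end{equation}
By symmetry, $\int g_z\,d\nu_w=\int g_w\,d\nu_z\le\sup g_w$. So (\ref{harnack}) also gives $g_z\le R^{\sC}e^{-2\lambda w_1}$ on $D\cap\Lambda(w,2K)$. From any $y\in D\cap B_L$, the diffusion enters an anchored block before it has moved $M+1$ steps, and it spends no time in $\Lambda_z$ before then. Therefore
$$
g_z(y)\le R^{\sC}e^{-2\lambda y_1}\qquad\text{for all }y\in D\cap B_L .
$$
Note that this holds even if $y$ lies behind a narrow gap.

Take $U=B_L$ and $J=\int_{D\cap U}q_t\,dy$. The function in (\ref{excess}) has $\nu_z$-mean $\int_{D\cap U}g_zq_t\,dm\le R^{\sC}J$. By (\ref{harnack}), its value at $x$ is at most $R^{\sC}J+CJ^{1/d}$. The spectral theorem, Cauchy--Schwarz and $q_t\le1$ give
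$$
J\le CL^d\min\{1,e^{2\lambda L-\mu_1t}\}\le CL^de^{-\mu_1t/L}.
$$
Finally, $\mu_1\ge R^{-\sC}\eps_L^\beta$ by (\ref{gap}).
\end{proof}

To average over the environment, write an affinely independent $k$-tuple in terms of its circumcentre $z$ and its shape $\theta$:
\begin{equation}\label{Yeps}
Y_\eps=\big(z+\sqrt{1+\eps}\,\theta_i\big)_{1\le i\le k}.
\end{equation}
Here the $\theta_i$ are unit vectors whose affine hull contains $0$. By translation invariance and scaling, Lebesgue measure on $k$-tuples takes the form
\begin{equation}\label{polar}
(1+\eps)^{d(k-1)/2-1}\,d\eps\,dz\,\pi_k(d\theta).
\end{equation}
The measure $\pi_k$ is finite, since tuples of bounded circumradius and circumcentre form a bounded set.

We now set $\lambda_0=1/(6C_1)$ and $R_L^*=Le^{\lambda M_L^*}$. For $\lambda<\lambda_0$, Lemma \ref{lemrobust} gives
\begin{equation}\label{moment}
\E\big[(R_L^*)^{6C_1}\big]\le CL^{\sC}.
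\end{equation}

\begin{lemma}\label{lemann}
If $\lambda<\lambda_0$, then, for $L\geq L_1$, $L'\ge1$ and $t>0$,
$$
\E\big[\Phi_L(t);L_0>L'\big]\le CL^{\sC}e^{-c(\log L')^2}\,t^{-1/\beta}.
$$
\end{lemma}

\begin{proof}
If $\eps_L<1$, bound $\Phi_L$ by a sum over the subsets $Y$ that might attain $\eps_L$. Mecke's formula \cite[Chapter 4]{LP} turns the expected sum into an integral over $Y$, in the configuration $\omega\cup Y$. Apply Lemma \ref{lemrobust}, and integrate over $|\eps|<1$ and $|z|\le11L$ using (\ref{polar}). The result is at most
$$
CL^dt^{-1/\beta}\,\E\big[(R^*_L)^{\alpha C_1};L_*>L'\big].
$$
The contribution of $\eps_L=1$ obeys the same bound, because $e^{-x}\le Cx^{-1/\beta}$. Since $\alpha\le3$, Cauchy--Schwarz and (\ref{moment}) finish the proof.
\end{proof}

\section{Regeneration}\label{secreg}

\subsection{The renewal structure}

We adapt the construction of Sznitman and Zerner \cite{SZ}; see \cite{Shen} for a different adaptation to diffusions. Let $T_k$ be the hitting time of level $k$, and put
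$$
\Cc=B_3\cup\{x_1>2\}.
$$

\begin{definition}
A level $k\in100\Z$ with $k\ge31K$ is a \emph{regeneration level} if $T_k<\infty$, $\omega\cap B(X_{T_k},4)=\emptyset$, and $X_t\in X_{T_k}+\Cc$ for all $t\ge T_k$. Let $\tau_1<\tau_2<\cdots$ be the hitting times of these levels. The $i$-th piece is the path $X_{\tau_i+\cdot}-X_{\tau_i}$, run for time $\Delta_i=\tau_{i+1}-\tau_i$. We write $\rho_i$ for its maximal displacement.
\end{definition}

Under $\bP$, the diffusion may start inside a pocket, which makes the tail of $\tau_1$ too heavy for our purposes. We therefore use a second annealed law. Let $E_0$ be the event that the site $0$ begins an infinite good path in $\{x_1\le0\}$. It has positive probability, by (\ref{peierls}) and Lemma \ref{lemisland} applied downwards. Under $\bQ$, the environment is conditioned on $E_0$, and $X_0$ has law $\nu_0$. Both $E_0$ and $\nu_0$ are determined by $\omega\cap\{x_1\le30K\}$.

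Let $\bP^+$ be the annealed law of the diffusion started at $0$, when the Poisson process is restricted to $\{x_1>1\}\setminus B_4$. Proposition \ref{propreg} below shows, without using the next lemma, that there are almost surely infinitely many regeneration levels.

\begin{lemma}\label{lemrenew}
Under $\bP$ and under $\bQ$, the pieces are independent of one another and of the path up to $\tau_1$. Each has the law of the path under $\bP^+(\,\cdot\mid X\text{ stays in }\Cc)$, stopped at the first positive level in $100\Z$ that satisfies the regeneration conditions.
\end{lemma}

\begin{proof}
Let $\mathcal G_k$ be generated by $\omega\cap\{x_1\le k+1\}$ and the path up to $T_k$. Given $\mathcal G_k$, on $\{T_k<\infty\}$, the points above level $k+1$ are still Poisson. An obstacle that meets $X_{T_k}+\Cc$ has its centre either above level $k+1$ or in $B(X_{T_k},4)$.

Consider the $\mathcal G_k$-measurable event that this ball contains no point of level at most $k+1$. On it, the conditional probability that $k$ is a regeneration level is a constant $p_*$. Given also that $k$ is a regeneration level, the shifted future path and the shifted points above level $k+1$ have the conditioned law $\bP^+$. They determine which later levels are regeneration levels. Which earlier levels are is determined by $\mathcal G_k$, because the future stays above level $k-3$. Summing over $k$ and iterating proves the claim for $\bQ$.

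For $\bP$, apply the argument conditionally on $0\in\V$. In a bounded component the diffusion is recurrent and never regenerates. So the event $0\in D$ coincides almost surely with $\tau_1<\infty$.
\end{proof}

We write $(\Delta,\rho)$ for a pair with the common law of the $(\Delta_i,\rho_i)$. Since regeneration levels exist, $p_*>0$.

\subsection{Upper bounds}

\begin{prop}\label{propreg}
For every $\lambda>0$, there are infinitely many regeneration levels, almost surely under $\bP$ and under $\bQ$, and $\rho$ has finite moments of all orders. If $\lambda<\lambda_0$, then, for $t>0$ and $r\ge0$,
$$
\bQ\Big(\tau_2>t,\ \sup_{s\le\tau_2}|X_s|\ge r\Big)\le C(1+r)^{-1}t^{-\alpha}.
$$
\end{prop}

\begin{proof}
Fix $\omega$. After a preliminary stage, which lasts until $X$ enters the closure of a clear block, we divide time into \emph{rounds} numbered $n=L_0,L_0+1,\dots$. If round $n$ starts at $x$, it lasts until $X$ has left the cylinder
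$$
x+\{-n<y_1<10n,\ |y^\perp|<n^3\}
$$
and is next in the closure of a clear block. By induction, the path stays in $B_{n^4}$ until the end of round $n$, and it moves by at most $n/10$ after leaving the cylinder. In this round we use regularity at scale $L=n^5$.

The round is \emph{normal} if the cylinder is left through its top. It is \emph{successful} if it is normal and there is $k\in100\Z\cap[x_1+2n,x_1+3n]$ with the following property. At the point $x'$ where level $k$ is first reached during the round, $\omega\cap B(x',4)=\emptyset$, and the rest of the round is spent in $x'+\Cc$.

\smallskip
\noindent\emph{Step 1: conditionally on $\omega$ and the past,}
\begin{equation}\label{rounds}
P^\omega(\text{round $n$ is abnormal})\le e^{-\lambda n/2},\qquad P^\omega(\text{round $n$ is successful})\ge n^{-1/2}.
\end{equation}
The first bound follows from (\ref{back}) and (\ref{side}).

For the second, consider the points at which the round first reaches the levels $x_1+j$, $0\le j\le3n$. By (\ref{side}), with probability at least $1/2$, each is within $\ell$ of the preceding one. Their cells then form a $*$-connected family. By regularity, one of the points with $2n\le j\le5n/2$ lies in a cell that is not poor. Stop at the first such point.

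The islands within distance $\ell/2$ are less than $b$ steps across. So $X$ enters the block of a clear site $z$ before moving $b+2$ steps. The column above $z$ contains a clear site $z'$ between $5b$ and $7b$ steps above $z$, and a clear site $z''$ between $b$ and $3b$ steps above $z'$. By the Harnack chain used for (\ref{harnack}), with probability at least $c$ the diffusion reaches $B(o_z,1)$ before leaving $\Lambda(z,5K)$.

The column from $z$ to $z''$, with its detours, is a good path of at most $Cb^d$ sites. Because $z'$ is clear, all detours stay more than $20$ steps above or below the level of $z'$. Form a path in $\V$ by joining the gates of successive sites $w$ inside the sets $V_w$. Between $z'-10Ke_1$ and $z'+10Ke_1$, use instead the path belonging to the gate $o=o_{z'}$. By (G1), that path meets $V_w$ for both of these sites. The resulting path passes vertically through $o$. Apart from this vertical segment, it is below level $o_1-90$ before $o$, and above level $o_1+90$ afterwards.

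Apply Proposition \ref{proppoin}(1), and then shorten the parts before and after the vertical segment to self-avoiding paths on a fine grid. This gives a polygonal path in $\{h\ge\eps_0/4\}$, of length at most $Cb^d$, within distance $1$ of the original. By the Cameron--Martin formula, $X$ follows it at unit speed, to within $\eps_0/100$, with probability at least $e^{-Cb^d}$. From its endpoint near $o_{z''}$, the probability of ever returning to level $o_1+3$ is at most $CM_L^de^{-cb}\le1/2$, by (\ref{back}).

On these events, the level $k=o_1$ has the required property. Since $b^d=(\log L)^{1/4}$, the probability of success is at least $ce^{-Cb^d}-e^{-\lambda n/2}\ge n^{-1/2}$.

\smallskip
\noindent\emph{Step 2: let $N\ge4L_0$. If at most one round of index greater than $N/4$ is abnormal, and at least four rounds in $(N/2,N]$ are successful, then two of these four contain a regeneration time.}

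Let $\delta_n$ be the amount by which the starting level of round $n$ lies below the highest level reached so far. Always $\delta_{n+1}\le\delta_n+12n$, and after a normal round $\delta_{n+1}\le\max\{\delta_n-9n,n\}$. The deficit accumulated by round $N/4$ is at most $0.4N^2$, and the rounds up to $N/2$ remove it. Hence $\delta_n\le n$ for all $n\in(N/2,N]$, except possibly in the two rounds following the abnormal one.

If round $n$ is successful and $\delta_n\le n$, then its level $k$ is reached for the first time during that round, and the round ends above level $k+6n$. A later round $j$ descends at most $2j$ below its starting level, and gains at least $9j$ if it is normal. With only one abnormal round, the path never returns to level $k+2$. So $k$ is a regeneration level.

\smallskip
\noindent\emph{Step 3: conclusion.} Let $\mathcal B_N$ be the event that the assumptions of Step 2 fail. By (\ref{rounds}), $P^\omega(\mathcal B_N)\le Ce^{-c\sqrt N}$. Thus there are infinitely many regeneration levels. Let $I\ge L_0$ be the first index such that $\tau_2$ occurs by the end of round $I$. Lemma \ref{lemrobust} shows that $I$ has all moments, and $\sup_{s\le\tau_2}|X_s|\le I^4$. This proves the assertion about $\rho$.

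We allowed one abnormal round so that $\mathcal B_N$ stays unlikely whatever happens in a given round $j$. Indeed, on $\mathcal B_N$, either a round other than $j$, of index greater than $N/4$, is abnormal, or at most three rounds in $(N/2,N]\setminus\{j\}$ succeed. Use a union bound for the first case. For the second, bound the indicator by $8\cdot2^{-S}$, where $S$ counts these successes. Now apply the strong Markov property round by round, using (\ref{rounds}) for the rounds other than $j$ and Proposition \ref{proptime} for round $j$. For $j\le2N$ and $L=(2N)^5$, we obtain
$$
P^\omega(\mathcal B_N,\ \text{round $j$ lasts more than }s)\le Ce^{-c\sqrt N}s^{-1}\Phi_L(s/2).
$$
Under $\bQ$, this also applies to the preliminary stage, because the site $0$ is anchored.

If $\tau_2>t$ and $I\le2N$, then $L_0\le2N$, and one of at most $2N$ stages lasts more than $t/(2N)$. Therefore
$$
\bQ(\tau_2>t,\ N<I\le2N)\le\frac{CN^2}{t}\,\E\Big[\big(e^{-c\sqrt N}+\one_{L_0>N/4}\big)\Phi_L\big(t/(4N)\big)\Big].
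$$
By Lemma \ref{lemann}, this is at most $Ce^{-c(\log N)^2}t^{-\alpha}$. Sum over dyadic $N$.
\end{proof}

\section{A closing gap}\label{secneck}

\subsection{The conductance of a neck}

Consider the balls centred at the tuple $Y_\eps$ in (\ref{Yeps}). Suppose that $0$ is in the relative interior of the convex hull of the $\theta_i$, and let $E$ be their span. Write $x=z+y+r$, with $y\in E$ and $r\in E^\perp$, and put $w=w(r)=\eps+|r|^2$. The point $x$ lies outside these balls precisely when
\begin{equation}\label{section}
2\sqrt{1+\eps}\;\theta_i\cdot y<w+|y|^2\qquad\text{for all }i.
\end{equation}
Let $S_r$ be the set of solutions $y$ in a small fixed neighbourhood of $0$. Constants in this section may depend on $\theta$. Since $\max_i\theta_i\cdot y\ge c|y|$, the set $S_r$ is empty when $w\le0$. For small $w>0$ it satisfies
$$
(1-C|\eps|)\,w\Sigma\subset S_r\subset(1+C|\eps|+Cw)\,w\Sigma,\qquad \Sigma=\{y\in E:2\theta_i\cdot y<1\text{ for all }i\}.
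$$
Moreover, $S_r/w$ is star-shaped with respect to a fixed ball, because its defining functions are $C^1$-close to those of the simplex $\Sigma$.

We call the configuration a \emph{neck} if $k=d$. We then identify $E^\perp$ with $\R e$ for a unit vector $e$, and regard $r$ as a real number. At $\eps=0$, the vacant set near $z$ consists of two cusps, $r>0$ and $r<0$. They are joined if $\eps>0$ and separated if $\eps<0$. Define
$$
\kappa=\frac12e^{2\lambda z_1}|\Sigma|\Big(\int_\R(1+r^2)^{1-d}dr\Big)^{-1}.
$$
Fix a small $s>0$, and let $\eps\downarrow0$. The function
\begin{equation}\label{test}
f^{s}_\eps=\int_r^sw^{1-d}\Big/\int_{-s}^sw^{1-d}\quad\text{has energy }(1+O(s)+o(1))\,\kappa\eps^\beta\text{ in the neck }|r|<s .
\end{equation}
Conversely, for $y\in(1-s)\Sigma$, the curve $\gamma_y(r)=z+w(r)y+re$ lies in the neck. The map $(y,r)\mapsto\gamma_y(r)$ has Jacobian $w^{d-1}$. Cauchy--Schwarz along these curves shows that any $f$ has energy in the neck at least
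\begin{equation}\label{lower}
(1-O(s)-o(1))\,\kappa\eps^\beta\,\frac1{|\Sigma|}\int_{(1-s)\Sigma}\big|f(\gamma_y(s))-f(\gamma_y(-s))\big|^2dy .
\end{equation}
This is the conductance law of \cite{HFS}.

\subsection{The time spent behind the neck}

Now let $2\le k\le d+1$ and $\theta$ be arbitrary, and put $\omega_\eps=\omega\cup Y_\eps$. We add the subscript $\eps$ to objects defined from $\omega_\eps$.

\begin{prop}\label{proplimit}
Let $U\supset\Lambda_0$ be bounded and open. For almost every $(z,\theta,\omega)$ and every $a\ne0$, the quantity
$$
\one_{E_0}(\omega_\eps)\,E^{\omega_\eps}_{\nu_0}(\Theta_U-t)_+,\qquad \eps=at^{-1/\beta},
$$
converges as $t\to\infty$.
\end{prop}

\begin{proof}
Outside a null set, any $d+1$ points of $\omega_0$ are affinely independent, $Y_0$ is its only subset of circumradius $1$, and no point of $\omega$ is at distance $1$ from $z$. For small $\eps\ne0$, the configuration $\omega_\eps$ is then generic and $L_*$-regular. For each fixed $L$, it eventually satisfies $\eps_L\ge|\eps|$. In this proof, constants may depend on $(z,\theta,\omega)$, but not on $\eps$.

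The labels of the sites are eventually constant. Indeed, a site $z'$ with $Y_0\subset\Lambda(z',30K)$ is eventually bad. For any other site, (G1) and (G2) do not involve $Y_\eps$, and (G3) is decided by the signs of finitely many algebraic functions of $\eps$. So we may assume that $E_0$ holds throughout. The sets $V_{z'}$ of the good sites are far from $z$ and do not vary. It follows that $\nu_0$ does not vary, and that $\V_0$ has a unique unbounded component $D_0$.

\smallskip
\noindent\emph{Step 1: the limiting components.} Let $Z=\{h_0\ge0\}$, and suppose that $h_0(x)=0$. If $x$ is not in the convex hull of its nearest points of $\omega_0$, then near $x$ the sets $\V_0$ and $Z$ are the open and closed regions above one Lipschitz graph. Otherwise, Carath\'eodory's theorem makes $x$ the centre of a subset of circumradius $1$. Then $x=z$, and (\ref{section}) describes a neighbourhood of $x$. If $k=d+1$, then $z$ is isolated in $Z$. If $k\le d-1$, then $\V_0$ is connected near $z$, because $E^\perp\setminus\{0\}$ is connected.

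Thus the components of $\V_0$ form a locally finite family, and their closures are disjoint except possibly at the centre of a neck. Say that there is a \emph{pocket} if $a>0$, the tuple forms a neck with $z\in Z$, the cusp $r>0$ lies in $D_0$ for a suitable orientation of $e$, and the other cusp lies in a bounded component $W$. If there is no pocket, set $W=\emptyset$. Every other bounded component is eventually cut off from $D_\eps$. It is cut off either by a closed shell on which $h_0<0$, or, when $\eps<0$, by such a shell together with the empty section $S_0$. Each compact subset of $D_0\cup W$ eventually lies in $D_\eps$.

\smallskip
\noindent\emph{Step 2: the spectrum.} We claim that, if $f_\eps\in\F_\eps$ and $\En_\eps(f_\eps)=O(|\eps|^\beta)$, then along a subsequence
\begin{equation}\label{compact}
f_\eps\one_{D_\eps}\to\chi\one_W\quad\text{in }L^2(U,m)
\end{equation}
for a constant $\chi$, and that $\liminf\eps^{-\beta}\En_\eps(f_\eps)\ge\kappa\chi^2$ if there is a pocket.

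By (\ref{gap}), the functions are bounded in $L^2$ on bounded sets. Their energies tend to zero, so along a subsequence they converge to constants in $H^1_{\rm loc}(D_0)$ and $H^1_{\rm loc}(W)$. The constant on $D_0$ is zero by (\ref{hardytwo}). By (\ref{gap}) again, the integral of $f_\eps^2$ over $D_\eps\cap U\cap\{h_\eps<\delta\}$ is $O(\delta+\sqrt{|\eps|})$. Together with Step 1, this proves (\ref{compact}). The energy bound follows from (\ref{lower}), on letting $\eps$ and then $s$ tend to zero.

Apply the claim to normalized eigenfunctions, and write $m_W=m(W\cap U)$. If $m_W=0$, it shows that $\mu_1/|\eps|^\beta\to\infty$. Since $t|\eps|^\beta=|a|^\beta$, we then have $q_t\to0$ in $L^2$.

If $m_W>0$, use the test function (\ref{test}), extended by $1$ on the side of the pocket and by $0$ on the other side. With the claim, it gives $\mu_1/\eps^\beta\to\kappa/m_W$. The first eigenfunction converges to $m_W^{-1/2}\one_W$. Also $\mu_2/\eps^\beta\to\infty$, since two orthonormal functions cannot both converge to multiples of $\one_W$. Hence
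$$
q_t\one_{D_\eps}\to e^{-\kappa a^\beta/m_W}\one_W\quad\text{in }L^2(U,m).
$$

Write $g_\eps=G_\eps(d\nu_0/dm)$. By (\ref{excess}), the quantity in the proposition equals $\int_{D_\eps\cap U}g_\eps q_t\,dm$. By (\ref{gbound}) and Lemma \ref{lemhit},
\begin{equation}\label{guniform}
g_\eps\le C,\qquad \En_\eps(g_\eps)\le C,\qquad g_\eps(y)\le Ce^{-\lambda y_1-\sqrt{|y|}}.
\end{equation}
The limit is therefore zero if $m_W=0$. It remains to show that, if there is a pocket, $g_\eps$ converges on $W$.

\smallskip
\noindent\emph{Step 3: $g_\eps$ converges on $D_0$.} By interior estimates, the family is precompact for locally uniform convergence. Any limit $g$ satisfies (\ref{guniform}) on $D_0$. Passing to the limit in the weak equation gives $\En_0(g,\varphi)=\int\varphi\,d\nu_0$ for $\varphi\in C_c^\infty(\R^d\setminus\{z\})$. Here Step 1 lets us first cut $\varphi$ off near the other components.

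Let $\tilde g$ be the difference of two limits. Since $D_0$ is Lipschitz away from $z$, we may use $\varphi^2\tilde g$ as a test function. This gives
$$
\int_{D_0}\varphi^2|\nabla\tilde g|^2dm\le4\int_{D_0}\tilde g^2|\nabla\varphi|^2dm .
$$
Let $\varphi$ increase to $1$. The cost of the cut-off at infinity vanishes by (\ref{guniform}). The cost of the cut-off at distance $\delta$ from $z$ is $O(\delta^{2d-3})$. So $\tilde g$ is constant, and it is zero by (\ref{guniform}).

\smallskip
\noindent\emph{Step 4: passage through the neck.} We use an energy decay argument of Saint-Venant type \cite{Tou}. For $|r|<s$, let $J(r)$ be the integral of $|\nabla g_\eps|^2dm$ over the part of $D_\eps$ on the pocket's side of the section $S_r$. There is no source in that part. Testing the equation with cut-offs in $r$, and with their products with $g_\eps$, gives for almost every $r$
$$
\int_{S_r}\partial_rg_\eps\,e^{2\lambda x_1}dy=0,\qquad J(r)=\int_{S_r}g_\eps\,\partial_rg_\eps\,e^{2\lambda x_1}dy .
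$$
The first identity allows us to subtract a constant from $g_\eps$ in the second. The Poincar\'e inequality on the star-shaped section then gives $J(r)\le Cw(r)J'(r)$.

If $s$ is small, then $1/C\ge d\,w'(r)$ on $[0,s]$, so $J/w^d$ is non-decreasing there. Hence $J(r)\le Cw(r)^d$ on $[0,s]$. The same bound holds on $[-s,0]$, since $J(r)\le J(0)\le C\eps^d$ there.

The ball of radius $cw(r)$ about $z+re$ lies in the neck, and the interior gradient estimate gives $|\nabla g_\eps(z+re)|\le C$ for $|r|\le s/2$. Since $J(0)\to0$, any limit of $g_\eps$ on $W$ is constant. By the gradient bound, this constant is $g_*=\lim_{r\downarrow0}g(z+re)$. The limit in the proposition is therefore $g_*m_We^{-\kappa a^\beta/m_W}$.
\end{proof}

\section{The proof of Theorem \ref{thmthree}}\label{sectail}

We first find the tail of the time spent in a fixed set.

\begin{lemma}\label{lemfixed}
If $\lambda<\lambda_0$ and $U\supset\Lambda_0$ is bounded and open, then $t^\alpha\bQ(\Theta_U>t)$ has a finite limit as $t\to\infty$.
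\end{lemma}

\begin{proof}
Let $F_t(\omega)=\one_{E_0}E^\omega_{\nu_0}(\Theta_U-t)_+$. Choose $L_U$ with $U\subset B_{L_U}$, and put $L=L_0\vee L_U$, $\hat L=L_*\vee L_U$ and $\hat R=R^*_{\hat L}$. Then $F_t\le\Phi_L(t)$. Splitting according to the value of $\hat L$, and using Cauchy--Schwarz, (\ref{moment}) and Lemma \ref{lemrobust}, we find that $\E[\hat L^d\hat R^{4C_1}]<\infty$.

The contribution of $\{\eps_L=1\}$ to $\E F_t$ is thus $O(t^{-3})$, which is $o(t^{-1/\beta})$. Otherwise $\eps_L$ is almost surely attained by a single subset. Apply Mecke's formula and (\ref{polar}), and substitute $\eps=at^{-1/\beta}$. Up to $o(1)$, the quantity $t^{1/\beta}\E F_t$ equals
$$
\sum_{k=2}^{d+1}\frac{u^k}{k!}\int\one_{|\eps|<1}(1+\eps)^{d(k-1)/2-1}\,\E\big[F_t(\omega_\eps);\ Y_\eps\text{ attains }\eps_L\text{ in }\omega_\eps\big]\,da\,dz\,\pi_k(d\theta).
$$
The random integrand is dominated by $C\one_{|z|\le11\hat L}\hat R^{C_1}\exp\{-|a|^\beta\hat R^{-C_1}\}$, which is integrable.

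By Proposition \ref{proplimit}, $F_t(\omega_\eps)$ converges almost everywhere. The restriction to the event that $Y_\eps$ attains $\eps_L$ does not change the limit. Indeed, along any sequence on which this event fails, $\eps_L$ is bounded below, so $F_t(\omega_\eps)\to0$. By dominated convergence, $t^{1/\beta}\int_t^\infty\bQ(\Theta_U>s)ds$ converges. The monotone density theorem \cite[Section 1.7]{BGT} gives the result.
\end{proof}

The next lemma supplies lower bounds from two explicit traps.

\begin{lemma}\label{lemlower}
For every $\lambda>0$ and all large $t$, we have $\bE(\Delta-t)_+\ge ct^{-1/\beta}$. If $\lambda$ is large enough, then $\bE\Delta=\infty$.
\end{lemma}

\begin{proof}
We work under $\bP^+$. Let $k\in100\Z$ be positive. Let $A$ be an event in $\mathcal G_k$ on which the path reaches level $k$ within $\Cc$, has already prevented regeneration at the levels in $(0,k)$, and finds no point of level at most $k+1$ in $B(X_{T_k},4)$. By Lemma \ref{lemrenew} and its proof,
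\begin{equation}\label{lowerprinciple}
\bE(\Delta-t)_+\ge p_*\,\bE^+\big[(T_k-t)_+;A\big].
\end{equation}
We will prescribe the points of $\omega$ in $\Omega_k=\{|x^\perp|<50,\ x_1\le k+1\}$.

For the first claim, take $k=100$. Let $\omega\cap\Omega_k$ consist of a neck $Y_\eps$ and one more point. We require that $z\in B(50e_1,1)$, that $0<\eps<t^{-1/\beta}$, and that $\theta$ lies in a fixed compact set of necks of positive $\pi_d$-measure. The extra point lies within $s/10$ of $z-(1+4s)e$, for a small fixed $s$. By (\ref{polar}), such configurations have probability at least $ct^{-1/\beta}$.

The extra ball covers the section $S_{-5s}$ and misses $\{r\ge-3s\}$, so it closes off a pocket. The axis $r\geq0$ joins this pocket to the outside. Extend (\ref{test}) by $1$ on the pocket and by $0$ elsewhere. This gives a function $0\le f\le1$, supported in $B(z,1)$, with $\|f\|^2_{L^2(m)}\ge c$ and $\En(f)\le C/t$.

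Let $\zeta$ be the exit time of $B(z,9)$, and let $G'$ and $\mathcal A'$ be the Green function and the negative generator of the process killed at $\zeta$. For $x\in\partial B(z,5)$, comparison with the obstacle-free shell $B(z,9)\setminus\overline{B(z,5/2)}$ gives $G'(x,\cdot)\ge c$ on $\partial B(z,3)$. By the minimum principle, the same bound holds in the pocket and the neck. By Jensen's inequality for the spectral measure,
$$
E_x^\omega(\zeta-t)_+=\int G'(x,y)P_y^\omega(\zeta>t)\,m(dy)\ge c\langle f,e^{-t\mathcal A'}f\rangle\ge c\|f\|^2e^{-t\En(f)/\|f\|^2}\ge c .
$$
The diffusion travels from $0$ to $\partial B(z,5)$, and from any point of $\partial B(z,9)$ to level $100$ near the axis, in the manner required by $A$, each with probability at least $c$. Now (\ref{lowerprinciple}) gives the first claim.

For the second claim, let $\lambda\ge1$ and let $k$ be large. Consider the side and the top of the cylinder $\{|x^\perp|\le5,\ 30\le x_1\le k-50\}$. With probability at least $e^{-\sC k}$, all points of $\omega\cap\Omega_k$ lie within $1/2$ of this surface, and their obstacles cover it.

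The diffusion runs up to a point $x$ of level $k-60$, within $\{|x^\perp|<1,\ x_1>-1\}$, with probability at least $ce^{-\sC k}$. The capacity between $B(x,1)$ and the mouth of the tube is at most $C$, as a cut-off between levels $30$ and $31$ shows. Also $m(B(x,1))\ge ce^{2\lambda k}$. By the interior Harnack inequality, the mean time to return to the mouth is at least $ce^{2\lambda k}$. This return prevents regeneration at all levels in $(0,k)$.

Let the diffusion continue until it leaves $\{|x^\perp|<10,\ 20<x_1<k-40\}$. From any exit point, it reaches level $k$ along the outside of the tube, within $\{|x^\perp|<30,\ x_1>10\}$, with probability at least $ce^{-\sC k}$. Hence (\ref{lowerprinciple}) gives $\bE\Delta\ge ce^{(2\lambda-\sC)k}$. Let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmthree}]
Put $F(t)=\bP(\Delta>t)$ and $F_r(t)=\bP(\Delta>t,\rho\le r)$. Proposition \ref{propreg} gives
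\begin{equation}\label{apriori}
F(t)+\bQ(\tau_1>t)\le Ct^{-\alpha},\qquad F(t)-F_r(t)\le Cr^{-1}t^{-\alpha}.
\end{equation}
Let $U=\{x_1<H,\ |x|<H^2\}$, and let $c_H$ be the limit in Lemma \ref{lemfixed}. Let $n_H$ be the $\bQ$-mean number of pieces that start at a level at most $H+3$. Let $n_{H,r}$ be the mean number of pieces for which $B(X_{\tau_i},r+1)\subset U$. Both counts are at most $H$, and whether the $i$-th piece is counted depends only on the path up to $\tau_i$. By the law of large numbers and bounded convergence, $n_H/H$ and $n_{H,r}/H$ tend to the same positive limit.

Only the initial segment and the pieces counted by $n_H$ can visit $U$. If $\Theta_U>t$, then either one of them lasts more than $(1-\delta)t$, or two of them last more than $\delta t/(H+1)$. The second possibility has probability $O(t^{-2\alpha})$, by independence and (\ref{apriori}). Letting $t\to\infty$ and then $\delta\to0$, we obtain
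$$
c_H\le C+n_H\liminf_{t\to\infty}t^\alpha F(t),
$$
with $C$ independent of $H$. Conversely, $\Theta_U>t$ if a piece counted by $n_{H,r}$ has $\rho_i\le r$ and $\Delta_i>t$. Bonferroni's inequality gives
$$
c_H\ge n_{H,r}\limsup_{t\to\infty}t^\alpha F_r(t).
$$
Divide by $H$ and let $H\to\infty$. Then let $r\to\infty$, using (\ref{apriori}). This shows that $t^\alpha F(t)$ converges. The limit is finite by (\ref{apriori}), and positive by Lemma \ref{lemlower}.
\end{proof}

\section{The proof of Theorems \ref{thmone} and \ref{thmtwo}}\label{secend}

Let $Z_i=X_{\tau_{i+1}}-X_{\tau_i}$. The law of a piece is invariant under the orthogonal maps that fix $e_1$. So $\bE Z_1=\bar ze_1$, for some $\bar z\ge100$. Let $N(t)$ be the number of regeneration times up to $t$. Almost surely, $N(t)/t\to1/\bE\Delta\in[0,\infty)$. Since $\rho$ has all moments, $\max_{i\le n}\rho_i=o(\sqrt n)$. Hence $X_t/t\to ve_1$, where
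$$
v=\bar z/\bE\Delta .
$$

\begin{proof}[Proof of Theorem \ref{thmone}]
Theorem \ref{thmthree} gives $\bE\Delta<\infty$, so $v>0$. We have
$$
X_{\tau_{n+1}}-v\tau_{n+1}e_1=X_{\tau_1}-v\tau_1e_1+\sum_{i\le n}(Z_i-\bar ze_1)-v\sum_{i\le n}(\Delta_i-\bE\Delta)e_1 .
$$
Let $d\ge3$, so that $1<\alpha<2$. The first sum has order $\sqrt n$, uniformly over its partial sums, and is negligible. By Theorem \ref{thmthree}, the partial sums of $\Delta_i-\bE\Delta$, divided by $n^{1/\alpha}$, converge in the Skorokhod topology to a centred $\alpha$-stable process with no negative jumps. That process is almost surely continuous at each fixed time, so we may substitute $N(st)$ for the index. The age $t-\tau_{N(t)}$ is tight, because $\bE\Delta<\infty$, and $X_t-X_{\tau_{N(t)}}=o(\sqrt t)$. This proves the first assertion.

If $d=2$, then $\alpha=3$, so $Z_i-v\Delta_ie_1$ has finite variance and $\max_{i\le n}\Delta_i=o(\sqrt n)$. Donsker's theorem and the same time change give the Brownian limit. Its covariance is diagonal, by reflection symmetry. The first entry is positive because $\Delta$ has a power-law tail while $Z_1$ has all moments. The second is positive because, when $\omega\cap\Omega_{100}=\emptyset$, a piece can end away from the axis.
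\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwo}]
The law of large numbers was proved above, and Lemma \ref{lemlower} gives $v=0$ for large $\lambda$. Let $d\ge3$ and $v>0$. Since $1/\beta<1$, Lemma \ref{lemlower} gives $\bE\Delta^2=\infty$. If $\Delta'$ is an independent copy of $\Delta$, Esseen's concentration inequality \cite{Ess} gives, for each $A'>0$,
\begin{equation}\label{esseen}
\sup_x\bP\big(\tau_n\in[x,x+A'\sqrt n]\big)\le CA'\,\bE\big[(\Delta-\Delta')^2\wedge A'^2n\big]^{-1/2}\longrightarrow0 .
\end{equation}
By Kolmogorov's maximal inequality, $(X_t\cdot e_1-\bar zN(t))/\sqrt t$ is tight. It therefore suffices to show that $\bP(n\le N(t)<n+j)\to0$ uniformly in $n$, where $j=\lceil A''\sqrt t\rceil$ and $A''$ is fixed. By the law of large numbers, we may assume that $n\ge ct$. On this event, $0\le t-\tau_n<\tau_{n+j}-\tau_n$, and the last quantity has mean $O(\sqrt t)$. Markov's inequality and (\ref{esseen}) complete the proof.
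\end{proof}

\appendix

\section{The proof of Proposition \ref{proppoin}}\label{appa}

We may discard the points of $\omega$ outside $\Lambda'$, since this does not change $h\wedge1$ on $\Lambda(x,s+2)$. If no points remain, the claim is the usual Poincar\'e inequality.

\medskip
\noindent\emph{The deformation.} Lemma \ref{lemdir} and a partition of unity give a smooth vector field $\xi$ on $\{0<h<\eps\}\cap\Lambda(x,s+2)$ such that $|\xi|\le1$, and $\xi(y)\cdot(y-p)\ge\sqrt\eps/2$ for each point $p\in\omega$ nearest to $y$. Along its flow, $h$ increases at rate at least $\sqrt\eps$. Stop the flow as soon as $h\ge\eps/2$. This happens by time $t_0=\sqrt\eps/2$, and the stopped flow is continuous in the starting point. This proves the first assertion.

\medskip
\noindent\emph{A path with few segments.} Let $y\in V$, and let $y'$ be its image under the deformation. Deforming a path from $y$ to $o$ shows that $y'$ is joined to $o$ in $\{h\ge\eps/2\}\cap Q$, where $Q$ is the closure of $\Lambda(x,s+1)$. We claim that they are joined in this set by at most $N^{\sC}$ straight segments, each contained in one Voronoi cell of $\omega$. This is a form of Kerstein's reduction to the Voronoi network \cite{Ker}.

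The Voronoi cells cut $Q$ into a complex of convex polytopes with at most $N^{\sC}$ edges. On each face, $h=|\cdot-p|^2-1$ for some $p$, so $h$ is convex there. From the relative interior of a face, one can therefore move straight to its boundary without decreasing $h$. Thus $y'$ and $o$ are each joined to a vertex by at most $d$ segments.

Suppose that these two vertices are joined in $\{h\ge\eps/2\}$ within the $j$-skeleton, where $j\ge2$. Let $F$ be a $j$-face. If $h\ge\eps/2$ on $F$, replace the part of the path between its first and last visits to $F$ by a path in the connected set $\partial F$. Otherwise, choose a relative interior point of $F$ at which $h<\eps/2$, and project the part of the path in $F$ radially from this point onto $\partial F$. By convexity, this does not decrease $h$. After treating every $j$-face, we have a path in the $(j-1)$-skeleton. Descending to $j=1$ and erasing loops proves the claim.

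\medskip
\noindent\emph{The inequality.} We may take $f$ to be smooth in $V'$. Suppose that $\gamma(t)$ and $\varrho(t)$ are $1$-Lipschitz, with $0<\varrho\le(h(\gamma)\wedge1)/10$. The ball $B(t)=B(\gamma(t),\varrho(t))$ is then vacant, and the mean $\bar f(t)$ of $f$ over it satisfies
\begin{equation}\label{meanmove}
|\bar f'(t)|\le\sC\varrho(t)^{-d}\int_{B(t)}|\nabla f| .
\end{equation}

First let $\gamma$ be the stopped flow from $y$, and take $\varrho(t)=\sqrt\eps\,t/10$ for $0<t\le t_0$. Let $f'(y)$ denote the mean of $f$ over the final ball $B(y',\eps/20)$. Then $|f(y)-f'(y)|\le\sC\int\mathsf k(y,w)|\nabla f(w)|dw$, where
$$
\mathsf k(y,w)=\int_0^{t_0}\varrho(t)^{-d}\one_{w\in B(t)}dt\le\sC\eps^{-d/2}|y-w|^{1-d}\one_{|y-w|\le\sqrt\eps}.
$$
The definition of $\mathsf k$ gives $\int\mathsf k\,dw\le\sC\sqrt\eps$, and the displayed bound gives $\int\mathsf k\,dy\le\sC\eps^{(1-d)/2}$. By Schur's test,
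\begin{equation}\label{stageone}
\int_V|f-f'|^2\le\sC\eps^{1-d/2}\int_{V'}|\nabla f|^2\le\sC\sqrt\eps\,\eps^{-\beta}\int_{V'}|\nabla f|^2 .
\end{equation}

Next let $\gamma$ be the polygonal path from $y'$ to $o$, run at unit speed. Add a unit segment at $o$, traversed both ways, so that its length exceeds $1$. Take
$$
\varrho(t)=\tfrac1{10}\min\{h(\gamma(t)),\ \eps/2+t,\ 1\}.
$$
This radius begins at $\eps/20$ and ends at $1/10$. By (\ref{meanmove}) and Cauchy--Schwarz,
$$
|f'(y)-f_o|^2\le\sC\int\varrho^{1-d}dt\cdot\int\varrho(t)^{-1}\int_{B(t)}|\nabla f|^2\,dt .
$$
On each segment, $h$ is a quadratic in $t$ with leading coefficient $1$, and is at least $\eps/2$. So $h\ge\eps/2+(t-t_1)^2$, where $t_1$ is its minimizer on the segment. Since
$$
\int_\R(\eps+t^2)^{1-d}dt=\sC\eps^{-\beta},
$$
and $\int_0^1(\eps+t)^{1-d}dt$ is smaller, the first factor is at most $N^{\sC}\eps^{-\beta}$.

The function $\varrho$ is $\frac13$-Lipschitz. For any point $w$, each segment therefore contributes at most $\sC$ to $\int\varrho^{-1}\one_{w\in B(t)}dt$. So the second factor is at most $N^{\sC}\int_{V'}|\nabla f|^2$. Finally, $V\cap\{h<\delta\}$ has volume at most $N^{\sC}(\delta\wedge1)$. Integrating over $y$ in this set and adding (\ref{stageone}) completes the proof. \hfill$\Box$

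\section{Hypothesis \ref{hyp} below the threshold of the obstacles}\label{appb}

For $u<u_c$, the diameter of a cluster of obstacles has an exponential tail \cite[Chapter 3]{MR}. With probability tending to one, every cluster meeting $\Lambda(0,4K)$ therefore has diameter at most $\sqrt K$. Call a point of $\Lambda(0,3K)$ \emph{exterior} if it lies in the unbounded component of the complement of each of these clusters.

Any two exterior points are joined in $\V$ within distance $2\sqrt K$ of the segment between them. Indeed, the clusters are disjoint compact sets, and the outer boundary of a small neighbourhood of each is connected and vacant, so the segment can be diverted along these boundaries. Every point of a vacant path of diameter at least $K/10$ in $\Lambda(0,3K)$ is exterior, which gives the uniqueness in Hypothesis \ref{hyp}. The filled clusters are nested or disjoint, so there are exterior points within $2\sqrt K$ of $0$ and of $Ke_1/2$. Joining them gives the required path.

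\end{document}
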